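# A DEGENERATION FORMULA FOR REDUCED AND LOCALIZED GW-INVARIANTS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We extend J. Li's degeneration formula to virtual cycles that are reduced or localized by holomorphic two-forms. The formula holds for every projective semistable degeneration, in all dimensions, genera and degrees, and for every space of relative logarithmic two-forms. For log symplectic degenerations, among them the projective Kulikov models of types II and III, it expresses the reduced cycle of the general fiber through cycles of the components and a reduced diagonal. When the special fiber has two components we factor every term, with no condition on the forms, as a product of two classes with values in vanishing cycles.

## 0. INTRODUCTION

The degeneration formula of J. Li [Li] computes the virtual cycle of stable maps to a smooth variety from the relative virtual cycles of the pieces into which the variety breaks. For K3 surfaces and other holomorphic symplectic varieties, both sides vanish in nonzero degree. The curve counts of these varieties are carried by the *reduced* virtual cycle, which is obtained by removing the obstructions detected by holomorphic two-forms. The purpose of this paper is to prove a degeneration formula that retains the two-forms.

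We work over $\mathbb C$, with rational Chow and homology groups. Let $W\to B$ be a flat projective morphism from a smooth variety to a smooth affine curve. Let $t$ be a function on $B$ whose only zero is a simple zero at $0$. We assume that the fibers over $B^*=B-0$ are smooth and that $W_0=\bigcup_{i\in I}Y_i$ is a reduced simple normal crossings divisor. We put $\Omega=\Omega^1_{W/B}(\log W_0)$ and $T=\Omega^\vee$, and we fix an arbitrary finite-dimensional space
$$V\subset H^0(W,\Lambda^2\Omega),\qquad k=\dim V .$$

Let $\beta\in H_2(W_t)$, for small $t\ne0$, be a monodromy invariant class on which all holomorphic two-forms of the nearby fibers vanish. Every class that is effective on a very general nearby fiber is of this kind. Let $\beta_0\in H_2(W_0)$ be its image. After replacing $B$ by an étale neighborhood of $0$, the $n$-pointed genus $g$ stable maps to $W_0$ of class $\beta_0$ form the fiber $M_0$ of an open and closed substack $M\subset\overline M_{g,n}(W/B)$ that is proper over $B$. We will see that $M_t=\overline M_{g,n}(W_t,\beta)$ for small $t\neq0$.

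We treat reduction and localization together, by means of one cycle $[M_t]^V$. It is supported on the pairs $(f,\theta)\in M_t\times V$ with $\theta(\cdot,df)=0$. Up to the sign $(-1)^k$, its restriction to $\theta=0$ is the ordinary virtual cycle, and its restriction to any other $\theta$ is the localized cycle of Kiem and Li [KL1]. If $\theta(\cdot,df)=0$ forces $\theta=0$, it is the reduced cycle $[M_t]^{\rm red}$. We denote the specialization of these cycles to $t=0$ by $[M_0]^V$.

Our first formula (Theorem 2.3) needs no further hypothesis:
$$[M_0]^V=\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}[G_\eta]^V.\tag{0.1}$$
The sum runs over the weighted graphs of a sufficiently fine semistable refinement of $W$. No refinement is needed if no three components of $W_0$ meet. The number $\mathbf m(\eta)$ is the product of the edge weights $\mu_e$. Each vertex carries a space of relative maps to a component, $N_\eta$ is the logarithmic product of these spaces, and $G_\eta\subset N_\eta$ is the preimage of the diagonal $\Delta$. The map $\Phi_\eta$ glues. The cycle $[G_\eta]^V$ is defined from the components and the restrictions of the forms to them.

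The new feature is that a form may have a residue along the double locus. Such a form does not act on the obstructions of a single vertex. Instead it imposes Abel's theorem on the contact points, so that the intersection with $\Delta$ has excess. The residues, weighted by the $\mu_e$, define a map $\rho$ from the normal bundle of $\Delta$ to $V^\vee$. Suppose that the reduced cycle is defined over all of $B$, and that each residue is either zero or nowhere zero. Then we prove (Theorem 2.5)
$$[M_0]^{\rm red}=\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}\,\Delta^!_{\rm red}[N_\eta]^{\rm red}.\tag{0.2}$$
Here $\Delta^!_{\rm red}$ is the Gysin map formed with the bundle $\ker\rho$, and $N_\eta$ is reduced only by the forms that have no residue along the edges of $\eta$. In nonzero degree both hypotheses are automatic for a log symplectic form. Thus (0.2) applies to all projective Kulikov models of K3 and abelian surfaces, in every genus and for classes of every divisibility. Corollary 2.7 gives a numerical form.

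For an arbitrary form the residue has zeros, and the locus cut out by Abel's theorem is singular. In the setting of [Li], where $W_0=Y_1\cup_DY_2$, we remove both hypotheses. We attach to each side a class $\Psi_i$ with values in the vanishing cycles of a primitive of $\rho$, and we prove (Theorem 4.2) that in homology
$$[M_0]^V=(-1)^k\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}(\Psi_1\bullet\Psi_2).\tag{0.3}$$
We do not prove such a factorization for residues with zeros when there are more components; there (0.1) is our result. Also, the formulas compute reduced invariants only when the reduction extends over the special fiber.

The proof has three steps. We first show that two-forms annihilate the obstruction cone over the special fiber, by reading an obstruction as the leading term of a period. This is an analytic form of Bloch's semiregularity argument [Blo]. We then decompose the special fiber of a stack of curves that does not involve the forms. Finally we follow the forms through the deformation to the normal cone of $\Delta$.

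For $V=0$ our formula is the known one, pushed forward to the stack of ordinary stable maps. It is due to Li for two components (see [AMW, KLR] for the logarithmic version) and to Ranganathan [Ran] for normal crossings; see also [ACGS, MR]. Reduced degeneration formulas have been proved for particular families. Deformations to the normal cone are treated in [MPT, BOPY, BB]. For an elliptic K3 surface breaking into two rational elliptic surfaces, Maulik, Pandharipande and Thomas [MPT] proved a formula in primitive classes and announced one in all classes; see also the symplectic work of Lee and Leung [LL]. Blomme and Carocci [BC] proved a reduced formula for a degeneration of abelian surfaces. Kiem and Li [KL2] used a localized formula for certain surfaces. We know of no earlier formula for general families, or for K3 degenerations of type III.

Several ideas are borrowed. The parameter space $V$ is used as the $p$-fields are in [CL]. The decomposition step adapts arguments of [Li, NS, AW, Ran], and our logarithmic product is close to that of [Her]. The classes $\Psi_i$ are modeled on the broad sectors of quantum singularity theory; compare [KL3].

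Section 1 constructs the cycles and proves the period estimates. Section 2 derives (0.1) and (0.2) from three lemmas, which are proved in Section 3. Section 4 proves (0.3). The Appendix works out an example.

## 1. TWO-FORMS AND OBSTRUCTION THEORIES

**1.1. Cosections with parameters.** Let $X$ be a Deligne–Mumford stack of finite type, and let $\varepsilon:X\to\mathfrak B$ be a morphism to an Artin stack with a perfect relative obstruction theory [BF]. All our obstruction theories have global resolutions. Write $\mathfrak C_{X/\mathfrak B}\subset\mathfrak E=[E_1/E_0]$ for the intrinsic normal cone and the vector bundle stack.

A *cosection* is a fiberwise linear map $\sigma:\mathfrak E\to V^\vee$. It suffices that it be given over $X_{\rm red}$. We write $\sigma_\theta$ for its value on $\theta\in V$, and define the *null locus*
$$Z(X)=\{(x,\theta)\in X\times V:\ \sigma_\theta|_x=0\}.$$
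We call $\sigma$ *admissible* if it vanishes on the support of $\mathfrak C_{X/\mathfrak B}$.

**Definition 1.1.** *Let $\sigma$ be admissible, let $\mathfrak B$ have pure dimension, and let $\mathbf C\subset E_1$ be the preimage of $\mathfrak C_{X/\mathfrak B}$. We set*
$$[X]^V=(-1)^k\,0^!_{E_1,\sigma}[\mathbf C\times V]\in A_*Z(X),$$
*where $0^!_{E_1,\sigma}$ is the localized Gysin map of* [KL1] *for the cosection $\sigma_\theta$ over $X\times V$.*

**Lemma 1.2.** *(1) The Gysin restriction of $(-1)^k[X]^V$ to $\theta\in V$ is the virtual cycle localized by $\sigma_\theta$. For $\theta=0$ it is $[X]^{\rm virt}$.*

*(2) If $\sigma$ is surjective, then $Z(X)=X\times0$ and $[X]^V$ is the reduced cycle $[X]^{\rm red}=0^!_{\ker\sigma}[\mathbf C]$.*

*(3) Admissibility is preserved by base change. The operation $\varepsilon^!_V[\mathfrak B']=[X\times_{\mathfrak B}\mathfrak B']^V$ is additive in the cycle $[\mathfrak B']$. It commutes with proper push-forward of Deligne–Mumford type and with restriction to a Cartier divisor.*

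*(4) Suppose $\varepsilon$ factors through a smooth morphism $\mathfrak B'\to\mathfrak B$, with compatible obstruction theories and cosections. Then admissibility and $[X]^V$ are the same over $\mathfrak B'$ and over $\mathfrak B$.*

*(5) For a product with the sum of the cosections, $[X_1\times X_2]^V=(-1)^k\Delta_V^!([X_1]^V\times[X_2]^V)$, where $\Delta_V$ is the diagonal of $V$.*

*Proof.* The localized Gysin map is a bivariant class, and it is multiplicative for direct sums ([KO, Theorem 1.1] and [PV, Proposition 2.3]). This gives (1) and (5).

In (2), the cycle $[\mathbf C]$ is rationally equivalent in $\ker\sigma$ to the pull-back of $[X]^{\rm red}$. On such a pull-back, $0^!_{E_1,\sigma}$ is $(-1)^k$ times the localized top Chern class of the tautological section of the trivial bundle $V$ on $X\times V$ [KO, §2.4]. This gives $(-1)^k[X]^{\rm red}\times[0]$.

In (3), the cone of a base change lies in the base change of the cone. The three compatibilities hold for the cone cycles themselves, the last by a rational equivalence inside $\mathfrak C_{X/\mathfrak B}$ ([Vis], [BF], [Man]). We then apply the bivariant class.

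In (4), the map between the two bundle stacks is smooth and surjective, and one cone is the preimage of the other. ∎

**1.2. The universal degeneration.** Let $\mathcal W$ be the stack over $B$ of collections $(L_i,s_i)_{i\in I}$ of line bundles with sections, together with a trivialization of $\bigotimes L_i$ taking $\prod s_i$ to $t$. The divisors $Y_i$ define a smooth morphism $W\to\mathcal W$ with relative tangent bundle $T$.

Let $\mathfrak P$ be the Artin stack of maps from $n$-pointed prestable curves of genus $g$ to the fibers of $\mathcal W$. Over $B^*$ it is $\mathfrak M_{g,n}\times B^*$, where $\mathfrak M_{g,n}$ is the stack of prestable curves. A lift of $C\to\mathcal W$ to $W$ is a section of the smooth morphism $C\times_{\mathcal W}W\to C$. Hence $M\to\mathfrak P$ has a perfect obstruction theory given by $H^*(C,f^*T)$.

Two-forms act on obstructions through the logarithmic derivative of $f$. On the special fiber this is an additional datum. Let $\mathfrak P^\nabla\to\mathfrak P$ be the affine morphism parametrizing connections $\nabla_i:L_i\to L_i\otimes\omega_C$ for which the $s_i$ and the trivialization of $\bigotimes L_i$ are horizontal. It is an isomorphism over $B^*$. Let $\mathfrak S\subset\mathfrak P^\nabla$ be the reduced closure of $\mathfrak M_{g,n}\times B^*$.

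Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Call an $R$-point of $\mathfrak P$ *general* if its generic fiber is a smooth curve over $B^*$. The divisor of $s_i$ is then supported in the closed fiber. So étale locally, at a smooth point and at a node $xy=\varpi^l$ respectively,
$$s_i=(\text{unit})\cdot\varpi^a,\qquad s_i=(\text{unit})\cdot\varpi^ax^b\quad(b\in\mathbb Z).\tag{1.1}$$
Thus $d\log s_i$ is a section of $\omega_{C/R}$, and the connections extend over $R$. By the valuative criterion, $\mathfrak S\to\mathfrak P$ is finite.

Put $M^\dagger=M\times_{\mathfrak P}\mathfrak S$, with projection $\varepsilon:M^\dagger\to\mathfrak S$. At a point of $M^\dagger$, the connections define the pull-back of $d\log z_i$ for any local equation $z_i$ of $Y_i$. They therefore extend $df$ to a section $\delta$ of $f^*T\otimes\omega_C$. We define
$$\sigma_\theta:\ H^1(C,f^*T)\xrightarrow{\ \theta(\cdot,\delta)\ }H^1(C,\omega_C)=\mathbb C .$$
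By Serre duality, $\sigma_\theta=0$ exactly when $\theta(\cdot,\delta)=0$. Over $B^*$ this is the cosection of [KL1].

**1.3. Relative maps and their gluing.** A *graph* $\eta$ of $W$ is a connected graph with $n$ numbered legs and the following data.

- A vertex $v$ has a label $i(v)\in I$, a genus $g_v$, and a curve class $\beta_v$ on $Y_{i(v)}$.
- An edge $e$ joins vertices with different labels $i,j$. It has a weight $\mu_e\ge1$ and a connected component $D_e$ of $Y_i\cap Y_j$.

The total genus is $g$ and the total class is $\beta_0$. We set $\mathbf m(\eta)=\prod\mu_e$. Forgetting the $\beta_v$ and the $D_e$ gives the *type* $\tau$ of $\eta$.

Give $Y_i$ and $D_e$ the boundaries cut out by the remaining components. Then $T|_{Y_i}$ is the log tangent bundle of $Y_i$. Let $T_e$ be that of $D_e$. Let $M_v$ be the stack of stable log maps $f_v:C_v\to Y_{i(v)}$ of genus $g_v$ and class $\beta_v$. They have contact order $\mu_e$ with $D_e$ at a marking $q_e$ for each edge at $v$, and all other contact orders are zero.

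Put $\mathcal A=[\mathbb A^1/\mathbb G_m]$, and let $\mathfrak L_v$ be the corresponding stack of prestable log maps to $\mathcal A^{I-i(v)}$. We use two known facts.

(a) The stack $\mathfrak L_v$ is log smooth [AW, §3]. In particular the locus of trivial log structure, which is the stack of smooth pointed curves, is dense.

(b) Forgetting the log structure is a finite morphism from $\mathfrak L_v$ to the stack of ordinary prestable maps. This is the finiteness theorem of [AC, GS], applied with a family of curves itself as the target.

The obstruction theory of $M_v\to\mathfrak L_v$ is given by $H^*(C_v,f_v^*T)$.

For an edge with labels $i,j$, put $\mathcal D_e=\mathcal A^{I-\{i,j\}}$. The morphism $D_e\to\mathcal D_e$ is smooth with relative tangent bundle $T_e$. Define
$$\mathfrak G=\prod_v\mathfrak L_v\times^{\rm fs}_{\prod\mathcal D_e^2}\prod_e\mathcal D_e,\qquad N_\eta=\prod_vM_v\times_{\prod\mathfrak L_v}\mathfrak G ,$$
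where the first fiber product is taken in fine and saturated log stacks. The diagonal of $\mathcal D_e$ is log étale. So $\mathfrak G$ is log smooth, and it has the same dense open locus as $\prod\mathfrak L_v$. We give $N_\eta\to\mathfrak G$ the pulled-back obstruction theory, and define $G_\eta$ by the Cartesian square
$$\begin{array}{ccc}G_\eta&\longrightarrow&N_\eta\\ \downarrow&&\downarrow\\ \prod D_e&\xrightarrow{\ \Delta\ }&\prod D_e\times_{\mathcal D_e}D_e .\end{array}$$
Here $\Delta$ is a regular embedding with normal bundle $\bigoplus T_e$. If no three components of $W_0$ meet, then $N_\eta=\prod M_v$ and $\Delta$ is the ordinary diagonal.

Let $C$ be the curve obtained by gluing the $C_v$. The obstruction theory of $G_\eta\to\mathfrak G$ is given by the cohomology of
$$\mathcal T=\ker\Big(\bigoplus_vf_v^*T\to\bigoplus_eT_e\Big),$$
where the map takes the difference at each node.

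We also use the stack $\mathfrak L_v^{\rm ev}=\mathfrak L_v\times_{\prod\mathcal D_e}\prod D_e$, with products over the edges at $v$. The obstruction theory of $M_v\to\mathfrak L_v^{\rm ev}$ is given by $\mathcal T_v=\ker(f_v^*T\to\bigoplus T_e)$. All of these are the standard obstruction theories of spaces of sections and of fiber products. They are compatible with the evident exact sequences, as in the cutting-edges axiom of [Beh].

Let $\partial_{v,e}$ be the Euler vector field along $D_e\subset Y_{i(v)}$. It is a nowhere zero section of $T|_{D_e}$, with quotient $T_e$. The *residue*
$$\alpha_{v,e}(\theta)=\theta(\cdot,\partial_{v,e})$$
is a log one-form on $D_e$. It changes sign when $v$ is replaced by the other end of $e$. Hence $\sum_{v,e}\mu_e\alpha_{v,e}$ defines a homomorphism
$$\rho:\bigoplus_eT_e\longrightarrow(V/V_\eta)^\vee$$
on the normal bundle of $\Delta$. Here $V_\eta\subset V$ consists of the forms whose residues along all the $D_e$ vanish identically.

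The log derivative $\delta_v$ of $f_v$ has residue $\mu_e\partial_{v,e}$ at $q_e$. So $\theta(\cdot,\delta_v)$ has residue $\mu_e\alpha_{v,e}(\theta)$, and we obtain homomorphisms
$$\mathcal T\to\omega_C,\qquad \mathcal T_v\to\omega_{C_v},\qquad\text{and, for }\theta\in V_\eta,\quad f_v^*T\to\omega_{C_v}.$$
Taking $H^1$ gives cosections $\sigma$ on $G_\eta/\mathfrak G$ and on $M_v/\mathfrak L_v^{\rm ev}$. It also gives cosections with values in $V_\eta^\vee$ on each $M_v/\mathfrak L_v$, whose sum is a cosection $\sigma_N$ on $N_\eta/\mathfrak G$.

On $G_\eta$, the $V_\eta^\vee$-component of $\sigma$ is pulled back from $\sigma_N$. The composite of $\sigma$ with $\bigoplus T_e\to H^1(\mathcal T)$ is $\pm\rho$, since the trace on $H^1(\omega_C)$ is the sum of residues.

**1.4. Periods.** An *arc* is a map from the germ $S$ of a smooth algebraic curve, with coordinate $s$. We put $S_m=\{s^m=0\}$. General arcs in $\mathfrak S$ are defined as in §1.2. An arc in $\mathfrak L_v^{\rm ev}$ is *general* if its generic point has trivial log structure.

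**Lemma 1.3.** *(1) Consider a general arc in $\mathfrak S$ and a lift $f$ of its restriction to $S_m$ to $M^\dagger$. Let $o$ be the obstruction to extending the lift to $S_{m+1}$. There is a continuous family of $2$-cycles $\gamma_s$ in $W_{t(s)}$, with $\gamma_0=f_*[C_0]$, such that for every section $\theta$ of $\Lambda^2\Omega$,*
$$\frac1{2\pi i}\int_{\gamma_s}\theta=\pm s^m\sigma_\theta(o)+O(s^{m+1}).$$

*(2) Consider a general arc in $\mathfrak L_v^{\rm ev}$, with components $x_e:S\to D_e$, and a lift over $S_m$ to $M_v$, with obstruction $o$. Then*
$$\sum_e\mu_e\,x_e^*\alpha_{v,e}(\theta)=\epsilon\,d\big(s^m\sigma_\theta(o)+O(s^{m+1})\big),$$
*where $\epsilon=\pm1$ depends only on sign conventions.*

*Proof.* (1) Let $C\to S$ be the family of curves and let $\mathcal Y=C\times_{\mathcal W}W$. This is smooth and quasi-projective over $C$, and $f$ is a section of it modulo $s^m$. Remove finitely many smooth points $p_j$ from $C_0$, so that the remainder is affine and its image lies in an affine open subset of $\mathcal Y$. By smoothness, $f$ extends to a section $f_0$ over an étale neighborhood of the remainder [St, Tag 07M7]. It also extends to a section $f_1$ near each $p_j$.

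Choose coordinates $(x,s)$ on $C$ at $p_j$, and fiber coordinates $y$ on $\mathcal Y$. On a small circle around $p_j$ the two sections are given by functions $y_0,y_1$ with
$$y_1-y_0=s^m\xi_j(x)+O(s^{m+1}).$$
The $\xi_j$ form a Čech cocycle representing $\pm o$. Let $\gamma_s$ consist of the image of $f_0$ outside the circles, the image of $f_1$ inside them, and the cylinders $y_0+\lambda(y_1-y_0)$, $0\le\lambda\le1$, over the circles.

The form $\theta$ vanishes on the holomorphic pieces of $\gamma_s$. Near the circles, a local equation of $Y_i$ pulls back to $\mathcal Y$ as a unit times a power of $s$. So $\theta$ pulls back to a holomorphic relative two-form on $\mathcal Y/S$ there, including over $s=0$. The integral over the cylinders is therefore holomorphic in $s$, and equals
$$\pm s^m\sum_j\oint\theta(\xi_j,\delta)+O(s^{m+1}).$$
This sum of residues is the trace that defines $\sigma_\theta(o)$.

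(2) Make the same construction with target $Y_{i(v)}$. Include the $q_e$ among the $p_j$, and use smoothness to choose $f_1$ with $f_1(q_e)=x_e$. The $\xi_j$ then represent $\pm o$ in $H^1(\mathcal T_v)$, and the integral $p(s)$ over the cylinders has the same expansion.

The log form $\theta|_{Y_{i(v)}}$ is closed, by Deligne's theorem [PS, Chapter 4]. For $s\ne0$, the cycle $\gamma_s$ meets the boundary only at the points $x_e(s)$. Remove small discs around the $q_e$ and apply Stokes' theorem. It shows that $dp$ is $\pm2\pi i$ times the sum of the residues of $f_1^*\theta$ along the sections $q_e$. These residues are $\pm\mu_ex_e^*\alpha_{v,e}(\theta)$, with a sign independent of $e$. ∎

**Lemma 1.4.** *Let $\gamma_s\in H_2(W_{t(s)})$ be a flat family of classes over a punctured arc with $t(0)=0$. If $\gamma_s$ maps to $\beta_0$, and $\int_{\gamma_s}\theta\to0$ for every section $\theta$ of $\Lambda^2\Omega$, then $\gamma_s=\beta$.*

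For two components, a related statement appears in [TZ, §1.5].

*Proof.* We use the limit mixed Hodge structure $(\mathsf W,F)$ on $H^2(W_t)$ [PS, Chapter 11]. The monodromy is unipotent; let $\nu$ be its logarithm. The class $\lambda=\gamma_s-\beta$ is fixed by a power of the monodromy, so it is invariant and annihilates $\operatorname{im}\nu$. It maps to zero in $H_2(W_0)$, so it annihilates $\ker\nu$ by the local invariant cycle theorem. Thus it annihilates $\mathsf W_2=\ker\nu+\operatorname{im}\nu$.

The limits of the sections of $\Lambda^2\Omega$ span $F^2$. So $\lambda$ annihilates $F^2$ and, being rational, also $\overline{F^2}$. The quotient by $\mathsf W_2$ has only the Hodge types $(2,1)$, $(1,2)$ and $(2,2)$. Hence $\mathsf W_2+F^2+\overline{F^2}$ is the whole space, and $\lambda=0$. ∎

**Proposition 1.5.** *For small $t\ne0$ we have $M_t=\overline M_{g,n}(W_t,\beta)$. After shrinking $B$, the cosection on $M^\dagger/\mathfrak S$ is admissible. The $V_\eta^\vee$-valued cosections on $M_v/\mathfrak L_v$ and $N_\eta/\mathfrak G$ are admissible.*

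*Proof.* Over a small disc, $M$ consists of the maps whose class has image $\beta_0$. By properness, each connected component over the punctured disc contains a punctured arc converging to $M_0$. Two-forms integrate to zero on holomorphic curves, so Lemma 1.4 gives the first statement.

Work in a smooth chart of $\mathfrak S$, and embed $M^\dagger$ étale locally, with ideal $\mathcal I$, in a scheme $A$ smooth over the chart. An arc in $A$ that pulls $\mathcal I$ back to $(s^m)$ has a leading term $\mathcal I/\mathcal I^2\to(s^m)/(s^{m+1})$. This is a point of the normal cone, and its image in $H^1(f^*T)$ is the obstruction $o$ [BF, §4]. Up to a scalar, every nonzero point of the cone arises from an arc that is general in $\mathfrak S$. To see this, take a general arc through the corresponding point of the blow-up of $\mathcal I$.

Suppose the arc is centered over the small disc. Then the cycles $\gamma_s$ of Lemma 1.3(1) have class $\beta$. This follows from Lemma 1.4 if $t(0)=0$, and from the first statement otherwise. Their periods therefore vanish, and $\sigma_\theta(o)=0$. After shrinking $B$, every irreducible component of the cone meets the preimage of the disc. This proves the second statement.

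For $\theta\in V_\eta$, the left side in Lemma 1.3(2) is zero, so again $\sigma_\theta(o)=0$. The same argument gives admissibility on $M_v/\mathfrak L_v^{\rm ev}$. The last statement follows from Lemma 1.2(4), by taking products and changing the base. ∎

Let $Z\subset M\times V$ be the image of $Z(M^\dagger)$. We define $[M_t]^V\in A_*Z_t$, for all $t\in B$, by pushing $[M^\dagger]^V$ forward and restricting to the fiber. By Lemma 1.2(3), for $t\ne0$ this is the cycle of Definition 1.1 for $M_t\to\mathfrak M_{g,n}$, and $[M_0]^V$ is its specialization.

We call $V$ *regular* if $\sigma$ is surjective on $M^\dagger$. In that case we write $[M_t]^{\rm red}$ for $[M_t]^V$.

We will also need the following form of Abel's theorem.

**Lemma 1.6.** *If $W_0$ has two components, the form $\sum_e\mu_e\alpha_{v,e}(\theta)$ on $\prod_{e\ni v} D_e$ pulls back to zero on every arc in $M_v$.*

*Proof.* Here $\mathfrak L_v^{\rm ev}=\mathfrak L_v\times\prod D_e$. After a ramified base change, the induced arc in $\mathfrak L_v$ lifts to a resolution of singularities. It then agrees with a general arc modulo $s^m$, for any $m$. Keeping the original maps $x_e$, Lemma 1.3(2) shows that the form vanishes to order $m-1$. ∎

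## 2. DEGENERATIONS OF THE CYCLES

In this section we state three lemmas and deduce the degeneration formula from them. The lemmas are proved in Section 3.

**2.1. The first version of the degeneration formula.** Call a point of $\mathfrak P_0$ *transverse* if the following conditions hold.

- On each irreducible component of $C$ exactly one $s_i$ vanishes identically. We call $i$ the label of the component.
- On a component with label $i$, a section $s_j$ with $j\ne i$ vanishes only at nodes that join it to a component with label $j$.
- At such a node, $s_j$ and $s_i$ vanish to the same order on their respective branches.

For a point of $\mathfrak S_0$, the first condition implies the other two, by (1.1). Let $[\mathfrak S_0]^{\rm tr}$ be the part of the cycle $[\mathfrak S_0]$ formed by the components with transverse generic point.

**Lemma 2.1.** *The cosection on $G_\eta$ is admissible, and gluing defines a finite morphism $\phi_\eta:G_\eta\to M^\dagger$ compatible with the null loci. Moreover*
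$$\varepsilon^!_V[\mathfrak S_0]^{\rm tr}=\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\phi_{\eta*}[G_\eta]^V .$$

Let $\Sigma\subset\mathbb R^I$ be the standard simplex. Choose $d\geq1$ and a regular triangulation of $\Sigma$ that is unimodular for the lattice $\frac1d\mathbb Z^I$. Let $B'\to B$ be given by $t=t'^d$. The triangulation defines a projective toric modification $\mathcal W'\to\mathcal W\times_BB'$. We call $W'=W\times_{\mathcal W}\mathcal W'$ a *refinement* of $W$. It is semistable over $B'$, and its log tangent bundle is the pull-back of $T$. Its components are indexed by the vertices of the triangulation, if we allow them to be empty or disconnected.

Let $M'$ be the stack of stable maps to fibers of $W'$ whose stabilized projection to $W$ lies in $M$. The graphs of $W'$ are required to have total class projecting to $\beta_0$. We mark the other objects attached to $W'$ by a prime.

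**Lemma 2.2.** *For every refinement, the cosection on $M'^\dagger$ is admissible, and it is pulled back along a proper morphism $M'^\dagger\to M^\dagger$. There is a refinement for which $\varepsilon'^!_V[\mathfrak S'_0]^{\rm tr}$ pushes forward to $\varepsilon^!_V[\mathfrak S_0]$. If no three components of $W_0$ meet, we may take $W'=W$.*

Fix such a refinement. For a graph $\eta$ of $W'$, let $\Phi_\eta:G_\eta\to M_0$ be the morphism that glues, projects to $W_0$, and stabilizes.

**Theorem 2.3.** *For every $W$, $V$, $g$, $n$ and $\beta$ as in the introduction,*
$$[M_0]^V=\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}[G_\eta]^V\ \in A_*Z_0 ,$$
*where the sum runs over the graphs of $W'$.*

*Proof.* By Lemma 1.2(3), $[M_0]^V$ is the image of $\varepsilon^!_V[\mathfrak S_0]$. Apply Lemma 2.2, and then Lemma 2.1 to $W'$. ∎

Restricting to a point $\theta\in V$ gives a degeneration formula for the cycles of Kiem and Li. Restricting to $\theta=0$ gives the ordinary degeneration formula.

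**2.2. Statement of the reduced degeneration formula.** We now separate the diagonal from the vertices.

**Lemma 2.4.** *The map $\rho$ vanishes on the support of the normal cone of $G_\eta$ in $N_\eta$. Consequently, if $\rho$ is surjective over $G_\eta$, then specializing to the normal cone and intersecting with the zero section of $\ker\rho$ defines a Gysin map $\Delta^!_{\rm red}$. Furthermore:*

*(1) If $\rho$ and $\sigma$ are surjective over $G_\eta$, then $[G_\eta]^{\rm red}=\Delta^!_{\rm red}[N_\eta]^{\rm red}$.*

*(2) If $V_\eta=V$, then $[G_\eta]^V=\Delta^![N_\eta]^V$.*

In (1), $[N_\eta]^{\rm red}$ is the cycle reduced by $\sigma_N$, on the open neighborhood of $G_\eta$ where $\sigma_N$ is surjective. It is $[N_\eta]^{\rm virt}$ if $V_\eta=0$. When $N_\eta=\prod M_v$, Lemma 1.2(5) expresses it through the cycles $[M_v]^{V_\eta}$.

**Theorem 2.5.** *Suppose that $V$ is regular. Suppose also that the residue of each $\theta\in V$ along each component of the double locus of $W'_0$ is either zero or nowhere zero. Then in $A_*M_0$,*
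$$[M_0]^{\rm red}=\sum_\eta\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}\,\Delta^!_{\rm red}[N_\eta]^{\rm red}.$$

*Proof.* If $\theta\notin V_\eta$, one of its residues along the $D_e$ is nowhere zero. So $\rho$ is everywhere surjective. Now combine Theorem 2.3 with Lemma 2.4(1). ∎

The condition on residues holds for every $V$ when $T$ is trivial, as in toroidal degenerations of abelian varieties. Indeed $\theta$ and $\partial_{v,e}$ then have constant coefficients on $D_e$. In the symplectic case, regularity is automatic as well.

**Corollary 2.6.** *Let $V=\mathbb C\theta$ with $\theta$ nondegenerate on $T$, and let $\beta_0\ne0$. Then $V$ is regular, and*
$$[M_0]^{\rm red}=\sum_{\eta\text{ with edges}}\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\,\Phi_{\eta*}\,\Delta^!_{\rm red}[N_\eta]^{\rm virt}+\sum_{\eta=\{v\}}\Phi_{\eta*}[M_v]^{\rm red}.$$

*Proof.* If $\theta(\cdot,\delta)=0$, then $\delta=0$ and the map is constant. So $V$ is regular. The form stays nondegenerate on $W'$, so every residue $\theta(\cdot,\partial_{v,e})$ is nowhere zero. In particular $V_\eta=0$ whenever $\eta$ has an edge. ∎

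For a Kulikov model, $\Lambda^2\Omega=\omega_{W/B}$ is trivial, so the corollary applies whatever the type of the degeneration.

**2.3. The numerical form.** Let $W_0=Y_1\cup_DY_2$ with $D$ connected, as in [Li]. For a graph with $r$ edges put $N_i=\prod_{i(v)=i}M_v$. Then $N_\eta=N_1\times N_2$, and we have evaluation maps $\mathbf q_i:N_i\to D^r$.

Suppose that $a:D\to J$ is a smooth morphism to an abelian variety, and that the residue maps $V$ isomorphically onto $a^*H^0(\Omega_J^1)$. For a two-component Kulikov model of K3 surfaces, $D$ is an elliptic curve and $a$ is the identity. For $r\ge1$ and $c\in J$, consider the smooth subvariety
$$F_c=\Big\{x\in D^r:\ \sum\mu_e\,a(x_e)=c\Big\}.$$
By Lemma 1.6, each connected component of $N_i$ maps into one $F_c$. Let $N_{i,c}$ be the union of the components that map into $F_c$.

Let $\gamma=\prod_l\psi_l^{b_l}\,\mathrm{ev}_l^*\gamma_l$ with $\gamma_l\in H^*(W)$. We take the $\gamma_l$ of even degree, since odd classes only add the usual signs. Let $\gamma^{(i)}$ be the product over the legs on the side of $Y_i$, and put
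$$\Psi_{i,c}(\gamma)=\mathbf q_{i*}\big(\gamma^{(i)}\cap[N_{i,c}]^{\rm virt}\big)\in H_*(F_c).$$

**Corollary 2.7.** *If $V$ is regular, then for $t\ne0$,*
$$\int_{[M_t]^{\rm red}}\gamma=\sum_{\eta\text{ with edges}}\frac{\mathbf m(\eta)}{|\mathrm{Aut}\,\eta|}\sum_{c\in J}\int_{F_c}\Psi_{1,c}(\gamma)\cdot\Psi_{2,c}(\gamma)+\sum_{\eta=\{v\}}\int_{[M_v]^{\rm red}}\gamma .$$

*Proof.* For $r\ge1$ we have $V_\eta=0$, and $\rho$ is the differential of $\sum\mu_ea(x_e)$. So $\ker\rho$ is the tangent bundle of $F_c$. On subvarieties of $N_{1,c}\times N_{2,c}$, the map $\Delta^!_{\rm red}$ is therefore the Gysin map of the diagonal of $F_c$. For $c\neq c'$, the product $N_{1,c}\times N_{2,c'}$ misses $\Delta$. Now apply Theorem 2.5. ∎

## 3. PROOF OF THE MAIN THEOREM

**3.1. Proof of Lemma 2.1.** We first describe $\mathfrak S$ near a transverse point $p$ of $\mathfrak P_0$. This is a variant of the local calculation in [Li, §4.4].

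Let $e$ run over the nodes that join different labels, and let $\mu_e$ be the order of vanishing there. Take a smooth chart $U$ of $\mathfrak M_{g,n}$ at the domain curve, on which these nodes have equations $xy=\lambda_e$. Put
$$\tilde U=\{t=c_e\lambda_e^{\mu_e}\text{ for all }e\}\subset U\times B\times\prod_e\mathbb G_m ,$$
where $c_e$ is the coordinate of the $e$-th factor. This is a reduced complete intersection, flat over $B$.

We map the curve over $\tilde U$ to $\mathcal W$ as follows. Near a node $e$ with labels $i,j$, take $(s_j,s_i)=(x^{\mu_e},c_ey^{\mu_e})$. Away from these nodes, near the components with label $i$, take $s_i=t$. Set all other sections equal to $1$. These maps glue uniquely, because the open substack of $\mathcal W$ where all $s_l$ with $l\ne i$ are invertible is isomorphic to $B$. The family carries the connections $d\log s_i$. It passes through $p$ for suitable values of the $c_e$, since a unit on the two branches of a node can be prescribed up to one constant.

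The map $\tilde U\to\mathfrak P\times_{\mathfrak M_{g,n}}U$ is injective on Artinian points over $t=0$. Indeed, suppose that $c_e$ and $c_e'$ give isomorphic maps. Then some unit $\phi$ at the node satisfies
$$\phi\,x^{\mu_e}=x^{\mu_e},\qquad \phi\,y^{\mu_e}=(c_e/c'_e)\,y^{\mu_e}.$$
Write $\phi=a_0+\sum a_lx^l+\sum b_ly^l$. Comparing the coefficients of $x^{\mu_e}$ and of $y^{\mu_e}$ gives $1=a_0=c_e/c_e'$.

By (1.1), every general formal arc through $p$ lifts to $\tilde U$. Hence the completed local ring at $p$ of the closure of $U\times B^*$ surjects onto that of $\tilde U$, with a kernel that vanishes on all general arcs. The kernel is therefore zero. So $\mathfrak S$ embeds in $\mathfrak P$ near $p$, and $\tilde U$ is a chart of it. On this chart the divisor of $t$ is $\prod\mu_e$ times the smooth locus $\{t=\lambda_e=0\}$. Thus
$$[\mathfrak S_0]^{\rm tr}=\sum_\tau\mathbf m(\tau)[\mathfrak S_\tau],\tag{3.1}$$
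where $\mathfrak S_\tau$ is the closure of the locus of transverse points with dual graph of type $\tau$.

Next we parametrize $\mathfrak S_\tau$. A point of $\mathfrak L_v$ gives a map $C_v\to\mathcal W_0$, on setting $s_{i(v)}=0$ and $L_{i(v)}=\bigotimes_{l\ne i(v)}L_l^{-1}$. At an edge with labels $i,j$, a point of $\mathfrak G$ identifies the fibers of $L_l$ on the two branches for $l\ne i,j$. To glue the maps we must also identify the fibers of $L_j$, and this determines the identification for $L_i$. These choices form a torsor $\mathfrak G_\tau\to\mathfrak G$ under $\prod_e\mathbb G_m$.

The log derivatives define connections on the $C_v$ with opposite residues at each node. So gluing gives a morphism $\mathfrak G_\tau\to\mathfrak P^\nabla_0$. It is finite, by (b) of §1.3 and because saturation and the gluing of pointed curves are finite. The stack $\mathfrak G_\tau$ is reduced, and a dense open substack of it parametrizes transverse maps together with an isomorphism of the dual graph with $\tau$. Hence $\mathfrak G_\tau$ maps onto $\mathfrak S_\tau$ with degree $|\mathrm{Aut}\,\tau|$.

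A point of $M\times_{\mathfrak P}\mathfrak G_\tau$ consists of a point of $\mathfrak G$ and of stable lifts $f_v$ that agree at the nodes. The identifications of the fibers of $L_j$ are determined by these lifts. So this fiber product is the disjoint union of the $G_\eta$ over all decorations $\eta$ of $\tau$.

Its obstruction theory over $\mathfrak G_\tau$ is given by $f^*T\subset\mathcal T$. The quotient $\mathcal T/f^*T=\bigoplus_e\mathbb C\,\partial_{v,e}$ is the relative tangent space of $\mathfrak G_\tau\to\mathfrak G$, and the cosections correspond under the inclusion. By Lemma 1.2(3) and (4), the cosection on $G_\eta/\mathfrak G$ is admissible and $\varepsilon^!_V[\mathfrak G_\tau]=\sum[G_\eta]^V$.

Finally apply $\varepsilon_V^!$ to (3.1). An isomorphism class $\eta$ occurs $|\mathrm{Aut}\,\tau|/|\mathrm{Aut}\,\eta|$ times among the decorations of $\tau$, which gives the formula. ∎

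**3.2. Proof of Lemma 2.2.** We compare $W'$ with $W$ by the method of [AW]. A *contraction* is a morphism $c:C'\to C$ of pointed prestable curves with $Rc_*\mathcal O_{C'}=\mathcal O_C$. Let $\mathfrak Q$ be the stack over $B'$ of commutative squares
$$\begin{array}{ccc}C'&\longrightarrow&\mathcal W'\\ {\scriptstyle c}\downarrow&&\downarrow\\ C&\longrightarrow&\mathcal W\times_BB'\end{array}$$
in which $c$ is a contraction and the map from $C'$ to the fiber product is stable. That fiber product is projective over $C$. Stabilization identifies $M'$ with $M\times_{\mathfrak P}\mathfrak Q$.

The morphism $\mathfrak Q\to\mathfrak P'$ is étale. Indeed, since $R^1c_*\mathcal O=0$, an infinitesimal deformation of the top row induces, by applying $c_*$, a unique deformation of $C$ and of the pairs $(L_i,s_i)$. Since $Rc_*c^*f^*T=f^*T$, the obstruction theory of $M'$ is pulled back from that of $M$. Since $c_*\omega_{C'}=\omega_C$, the connections descend from $C'$ to $C$ and the cosections agree.

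Put $\mathfrak S''=\mathfrak Q\times_{\mathfrak P'}\mathfrak S'$. We obtain a morphism $h:\mathfrak S''\to\mathfrak S$ with $M'^\dagger=M^\dagger\times_{\mathfrak S}\mathfrak S''$. It is proper and of Deligne–Mumford type, by the properness of stable maps. Here we use that a limit of isomorphisms of smooth curves is a contraction. This proves the first statement.

Over $B^*$, the morphism $h$ is the base change of $B'\to B$, which has degree $d$. As $t=t'^d$, it follows that
$$h_*[\mathfrak S''_0]=[\mathfrak S_0].$$
By Lemma 1.2(3), it remains to choose the refinement so that every component of $\mathfrak S''_0$ not contracted by $h$ is generically transverse.

We may restrict $\mathfrak P$ to a quasi-compact open substack containing the image of $M$. In a smooth chart of the normalization of $\mathfrak S$, the components of $\{t=0\}$ then give finitely many discrete valuation rings $R$. Each carries a general point of $\mathfrak P$. Send an irreducible component $C_a$ of its geometric closed fiber to the rational point
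$$\big(\operatorname{ord}_{C_a}s_i/\operatorname{ord}t\big)_{i\in I}\in\Sigma ,$$
and send a node to the segment joining the points of its two branches. Cut $\Sigma$ by rational hyperplanes, and apply the unimodular triangulation theorem [KKMS, Chapter III]. This gives a refinement in which all these points are vertices and all these segments are unions of edges.

A component of $\mathfrak S_0''$ that is not contracted is the center of an extension of one of the valuations $R$. We can construct the stable limit at this valuation explicitly. After a finite extension of $R$, blow up each node torically, inserting one rational component for each vertex of the triangulation interior to its segment. By (1.1), the resulting curve $C'$ maps to $\mathcal W'$, since the segment of each of its nodes lies in one cell.

Each component of $C'$ corresponds to a vertex of the triangulation, so the map is transverse. Each inserted component carries a section $s'_j$ with an isolated zero, so the map is relatively stable. By separatedness it is the limit. This proves the second statement.

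Suppose finally that no three components of $W_0$ meet. We may restrict to the open part of $\mathcal W$ where at most two sections vanish. There $\mathcal W_0'$ is obtained from $\mathcal W_0$ by inserting chains of $\mathbb P^1$-bundles. Scaling one of these bundles defines a $\mathbb G_m$-action on $\mathfrak Q_0$ over $\mathfrak P_0$ that preserves transversality. By §3.1, the orbit of a transverse point lies in $\mathfrak S''_0$.

A general point of a non-contracted component is isolated in its fiber over $\mathfrak P$, so it is fixed. A component of $C'$ that lies in an inserted bundle and is not contracted by $c$ would be moved by the scaling. So no such component exists, and exactly one $s_i$ vanishes identically on each component of $C$. Hence $[\mathfrak S_0]=[\mathfrak S_0]^{\rm tr}$. ∎

**3.3. Proof of Lemma 2.4.** Write $G=G_\eta$, $N=N_\eta$ and $\mathcal N=\bigoplus T_e$. Let $\mathfrak E$ and $\mathfrak F$ be the bundle stacks of $G/\mathfrak G$ and $N/\mathfrak G$. There is a surjection $p:\mathfrak E\to\mathfrak F|_G$ with kernel $\mathcal N$.

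The map $\mathcal N\to\mathfrak E$ takes the normal cone $C_{G/N}$ into $\mathfrak C_{G/\mathfrak G}$, and it pulls $\sigma$ back to $\pm\rho$. Since $\sigma$ is admissible, $\rho$ vanishes on the support of $C_{G/N}$. It then vanishes on the normal cone taken in any subvariety of $N$, so $\Delta^!_{\rm red}$ is defined.

We now use the double deformation of [KKP] and [Man, proof of Theorem 4.8]; for statement (2), compare [CKL]. Let $\mathfrak D\to\mathfrak G\times\mathbb A^1$ be the deformation of $\mathfrak G$ to the cone $\mathfrak C=\mathfrak C_{N/\mathfrak G}$. Let $\tilde{\mathfrak C}$ be the intrinsic normal cone of $G\times\mathbb A^1\to\mathfrak D$. By the results cited, $\tilde{\mathfrak C}$ embeds in the vector bundle stack
$$\tilde{\mathfrak E}=\{(a,b,u)\in\mathfrak E\times_G\mathfrak F|_G\times\mathbb A^1:\ p(a)=ub\}.$$
The fibers at $u=1$ and $u=0$ are $\mathfrak E$ and $\mathcal N\oplus\mathfrak F|_G$. The restrictions of $[\tilde{\mathfrak C}]$ to these fibers are $[\mathfrak C_{G/\mathfrak G}]$ and $[C_{G/\mathfrak C}]$, up to rational equivalence inside $\tilde{\mathfrak C}$.

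On $\tilde{\mathfrak C}$, the projections $a$ and $b$ are the functorial maps
$$\tilde{\mathfrak C}\to\mathfrak C_{G/\mathfrak G}\times\mathbb A^1,\qquad\tilde{\mathfrak C}\to\mathfrak C_{N\times\mathbb A^1/\mathfrak D}=\mathfrak C\times\mathbb A^1 .$$
Choose a complement $V_1$ of $V_\eta$ in $V$, and define
$$\tilde\sigma(a,b,u)=\big(\sigma(a)|_{V_1},\ \sigma_N(b)\big)\in V_1^\vee\oplus V_\eta^\vee .$$
Both $\sigma$ and $\sigma_N$ are admissible, so $\tilde\sigma$ vanishes on the support of $\tilde{\mathfrak C}$. For $u\ne0$ it is $\sigma$ with its second component divided by $u$. For $u=0$ it is $\pm\rho\oplus\sigma_N$.

In case (1), $\tilde\sigma$ is therefore surjective for all $u$. In case (2), its null locus is $Z(G)\times\mathbb A^1$. In both cases we may compute $[G]^V$ at $u=0$, from the cycle $[C_{G/\mathfrak C}]$.

Since $\mathfrak C$ is a cone over $N$, the cone $C_{G/\mathfrak C}$ is also the normal cone of $\mathfrak C|_G$ in $\mathfrak C$. Intersecting it with the zero section of $\ker\rho$ gives $\Delta^!_{\rm red}[\mathfrak C]$. It remains to apply the Gysin map of $(\mathfrak F,\sigma_N)$.

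In case (1) this is the Gysin map of the bundle stack $\ker\sigma_N$. It commutes with $\Delta^!_{\rm red}$, because $\Delta^!_{\rm red}$ commutes with flat pull-back. In case (2) we have $\Delta^!_{\rm red}=\Delta^!$, which commutes with the bivariant class of Kiem and Li. Both formulas follow. ∎

## 4. THE PRODUCT FORMULA FOR ARBITRARY TWO-FORMS

In this section $W_0=Y_1\cup_DY_2$ and $V$ is arbitrary. We fix a graph $\eta$, and keep the notation $\mathbf q_i:N_i\to D^r$ of §2.3. We use the classical topology and rational coefficients, so Deligne–Mumford stacks may be replaced by their coarse spaces when taking cohomology.

**4.1. The pairing.** Consider the closed $V^\vee$-valued one-form $\epsilon\sum\mu_e\alpha_{v,e}$ on $D^r$, where the ends $v$ are taken on the side of $Y_1$. By Lemma 1.6 its local primitives are locally constant on $\mathbf q_1(N_1)\cup\mathbf q_2(N_2)$. So it has a primitive $\varphi$ on a neighborhood $U$ of this set, vanishing on the set. Put $\varphi_1=\varphi$ and $\varphi_2=-\varphi$. The germ of $\varphi_i$ along $\mathbf q_i(N_i)$ is determined by the side of $Y_i$ alone.

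On $P=U\times V$ define $w_i(x,\theta)=\varphi_i(x)(\theta)$, and put
$$P_i=\{\operatorname{Re}w_i\ge0\}\subset P,\qquad Q=\{\operatorname{Re}(w_1(p_1)+w_2(p_2))\ge0\}\subset P\times P .$$
Let $Z_i\subset N_i\times V$ be the locus where $\theta(\cdot,\delta_v)=0$ for all vertices of label $i$. It maps to $w_i^{-1}(0)\subset P_i$, and $Z_1\times_PZ_2=Z(G_\eta)$.

For a map $q:Z\to P'$, write $H(Z\to P')=H^*(Z,q^!\mathbb Q_{P'})$ for the bivariant group of [FM]. Thus $H(Z_i\to P_i)$ is cohomology with coefficients in the Verdier dual of the vanishing cycles of $w_i$.

Massey's Thom–Sebastiani theorem [Mas, Lemma 1.2] states that $R\Gamma_{P_1\times P_2}\mathbb Q\to R\Gamma_Q\mathbb Q$ is an isomorphism along $w_1^{-1}(0)\times w_2^{-1}(0)$. By Verdier duality, the restriction
$$H(Z_1\times Z_2\to Q)\longrightarrow H(Z_1\times Z_2\to P_1\times P_2)\tag{4.1}$$
is an isomorphism. The set $Q$ contains the diagonal of $P$. We define
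$$\bullet:\ H(Z_1\to P_1)\otimes H(Z_2\to P_2)\longrightarrow H(Z_1\times_PZ_2\to P)=H_*^{\rm BM}(Z(G_\eta))$$
by taking the external product, inverting (4.1), and restricting to the diagonal. For $V=0$ this is the refined intersection product on $D^r$.

**4.2. The relative classes.** Fix $i$. Choose a projective resolution $\tilde{\mathfrak L}$ of $\prod_{i(v)=i}\mathfrak L_v$ near the image of $N_i$, and let $\tilde N_i\to N_i$ be its pull-back. Since $\tilde{\mathfrak L}$ is smooth, the obstruction theory of $\tilde N_i$ over $\tilde{\mathfrak L}\times D^r$ induces one over $D^r$.

The cosection descends to the latter over the reduced stack. Indeed, the kernel of the map of obstruction spaces consists of the obstructions with $m=1$ along arcs that are constant in $D^r$. Lemma 1.3(2) shows that $\sigma$ annihilates these.

The stack $\tilde N_i$ is projective over a product of spaces of stable maps, so it embeds in a smooth separated Deligne–Mumford stack $A^0$ [Kr]. Embed it in $A=A^0\times D^r$, with ideal $\mathcal I$. Represent the obstruction theory by a map of complexes
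$$[E_1^\vee\to E_0^\vee]\to[\mathcal I/\mathcal I^2\to\Omega_{A/D^r}]$$
that is surjective in degree zero. Choose a continuous complement $K$ of $T_{A/D^r}$ in $E_0$, and put $E=E_1/K$. The normal sheaf of $\tilde N_i$ in $A$ then injects fiberwise into $E$, and the obstruction cone in $E_1$ is the sum of the normal cone and $K$. The cosection descends to $E$.

**Lemma 4.1.** *After replacing $A$ by a neighborhood of $\tilde N_i$, the bundle $E$ and the cosection $\sigma$ extend continuously to $A$, and $E$ has a continuous section $\kappa$, with the following properties.*

*(1) The zero locus of $\kappa$ is $\tilde N_i$. Locally $\kappa=\sum g_ae_a$, where the $g_a$ generate $\mathcal I$, the $e_a$ are continuous sections, and the induced map from the normal sheaf to $E$ is the given one.*

*(2) We have $\sigma(\kappa)=\varphi_i$.*

*Proof.* Extend $E$ and $\sigma$ in any way, and choose a Hermitian metric. Sections of the stated form exist locally, and we patch them by a partition of unity. Since the normal cone injects into $E$, locally $|\kappa|\ge c|g|$ near $\tilde N_i$ for some $c>0$. This gives (1).

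Consider an arc in $A$ that pulls $\mathcal I$ back to $(s^m)$. The induced map $S_m\to\tilde{\mathfrak L}$ extends to a general arc, because $\tilde{\mathfrak L}$ is smooth. Summing Lemma 1.3(2) over the vertices gives $\varphi_i=s^m\sigma(o)+O(s^{m+1})$ along the arc. By (1), we also have $\sigma(\kappa)/s^m\to\sigma(o)$.

Now pass to a log resolution of $\mathcal I$, on which $\mathcal I$ has a local generator $g$. These estimates show that $\varphi_i/g$ is holomorphic, and that it agrees on $\{g=0\}$ with the continuous function $\sigma(\kappa)/g$. The resolution is proper, so $|\varphi_i-\sigma(\kappa)|/|\kappa|$ tends to zero along $\tilde N_i$. We may therefore replace $\sigma$ by
$$\xi\longmapsto\sigma(\xi)+\big(\varphi_i-\sigma(\kappa)\big)\frac{\langle\xi,\kappa\rangle}{|\kappa|^2}.$$
This map is continuous, agrees with $\sigma$ over $\tilde N_i$, and satisfies (2). ∎

Let $\sigma_\theta^*$ be the section of $E$ over $A\times V$ that is dual to $\sigma_\theta$ under the metric. Then
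$$|\kappa+\sigma_\theta^*|^2=|\kappa|^2+|\sigma_\theta^*|^2+2\operatorname{Re}w_i.\tag{4.2}$$
So over $P_i$ the section $\kappa+\sigma_\theta^*$ vanishes exactly on the preimage $\tilde Z_i\subset\tilde N_i\times V$ of $Z_i$. Multiply its localized Euler class by the orientation class of the submersion $A\times V\to P$, and push forward along $\tilde Z_i\to Z_i$. This defines
$$\Psi_i\in H(Z_i\to P_i).$$
The construction uses only the pair $(Y_i,D)$, the restrictions of the forms to $Y_i$, and the half of $\eta$ lying on $Y_i$. For $V=0$ it gives the class of $[N_i]^{\rm virt}$.

**Theorem 4.2.** *For every $V$, and for any choices made on the two sides,*
$$[G_\eta]^V=(-1)^k\,\Psi_1\bullet\Psi_2\quad\text{in }H^{\rm BM}_*(Z(G_\eta)).$$
*Consequently* (0.3) *holds in $H_*^{\rm BM}(Z_0)$.*

*Proof.* Let $A_1,A_2$ be the ambient spaces of the two sides. Let $E$, $\kappa$ and $\sigma$ now denote the direct sums of their data. Adding the two identities (4.2), we see that over $Q$ the section $\kappa+\sigma^*$ vanishes exactly on $\tilde Z_1\times\tilde Z_2$. Its localized Euler class thus defines an element of $H(Z_1\times Z_2\to Q)$, and this element restricts to $\Psi_1\times\Psi_2$.

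Put $A=A_1\times_{D^r}A_2$ and $\tilde G=\tilde N_1\times_{D^r}\tilde N_2$. By the definition of the pairing, $\Psi_1\bullet\Psi_2$ is the push-forward of
$$e(E,\kappa+\sigma^*_\theta)\cap[A\times V]\in H_*^{\rm BM}(Z(\tilde G)).\tag{4.3}$$

On $A$ we have $\sigma(\kappa)=\varphi_1+\varphi_2=0$. Consider the deformation of $A$ to the normal cone of $\tilde G$, with parameter $u$. By Lemma 4.1(1), $\kappa/u$ extends continuously over $u=0$, where it is the tautological section $\xi$ on the cone. It is orthogonal to $\sigma_\theta^*$ for all $u$. So the zero locus of $\kappa/u+\sigma^*_\theta$ is $Z(\tilde G)\times\mathbb C$, and (4.3) may be computed at $u=0$. Restoring the summand $K$, we find that it equals
$$e(E_1,\xi+\sigma_\theta^*)\cap[\mathbf C\times V],$$
where $\mathbf C$ is the obstruction cone of $\tilde G$ over $D^r$.

This is the homology class of $0^!_{E_1,\sigma}[\mathbf C\times V]$; compare the appendix of [KL1]. We check it on each irreducible cycle. The claim is clear for a cycle lying over the null locus. For any other cycle, both sides commute with proper push-forward, so we may blow up the null locus. Then $\sigma_\theta$ maps $E_1$ onto $\mathcal O(-\mathcal E)$, where $\mathcal E$ is the exceptional divisor, and the cycle lies in the kernel. The Euler class factors as the Gysin map of the kernel times $-[\mathcal E]$, which is the definition of Kiem and Li.

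Thus (4.3) is $(-1)^k[\tilde G]^V$. By Lemma 1.2(3) and (4), $[\tilde G]^V$ pushes forward to $[G_\eta]^V$. The last statement follows from Theorem 2.3. ∎

## 5. APPENDIX

**5.1. The bitangents of a plane sextic.** We evaluate Corollary 2.7 in a case where several contact orders occur. Let $f_3$ and $f_6$ be a general ternary cubic and sextic, and consider the family of double planes
$$z^2=f_3^2+tf_6 .$$
Blowing up one component of the special fiber resolves the $18$ nodes of the total space and gives a Kulikov model. Here $Y_1=\mathbb P^2$, the curve $D$ is $\{f_3=0\}$, and $Y_2$ is the blow-up of $\mathbb P^2$ at the $18$ points $p_j$ of $\{f_3=f_6=0\}$. Let $E_j$ be the exceptional curves. Take $g=n=0$, and let $\beta$ be the pull-back of the class $\ell$ of a line.

The classes on $Y_1$ and $Y_2$ are $\ell+qD$ and $\ell-qD$ for an integer $q$. Effectivity forces $q=0$, so $Y_1$ carries one vertex, of class $\ell$. Since the graph is a tree, each vertex on $Y_2$ has one edge. Their classes are $\ell-\sum_{j\in\Lambda}E_j$ and the $E_j$ with $j\in\Lambda$, where $|\Lambda|\le2$.

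In each case both sides map to the variety $F_c$ of divisors of the given contact type cut out by lines. A point of $F_c$ determines the line, so $\Psi_{1,c}=[F_c]$. The stack $N_2$ consists of reduced points, and $\mathrm{Aut}\,\eta$ is trivial.

| Size of $\Lambda$ | Weights | Points of $N_2$ | Contribution |
|---|---|---|---|
| $0$ | $(3)$ | the $9$ flex lines | $3\cdot9=27$ |
| $1$ | $(2,1)$ | the $4$ lines through $p_j$ tangent to $D$ elsewhere | $2\cdot18\cdot4=144$ |
| $2$ | $(1,1,1)$ | the line through the two points | $\binom{18}2=153$ |

The sum is $324$. This is the number of bitangents of a general plane sextic, and the Yau–Zaslow number for $\beta^2=2$. The ordinary degeneration formula gives zero for each of these graphs.

## REFERENCES

[AC] D. Abramovich and Q. Chen, *Stable logarithmic maps to Deligne–Faltings pairs II*, Asian J. Math. 18 (2014).

[ACGS] D. Abramovich, Q. Chen, M. Gross and B. Siebert, *Decomposition of degenerate Gromov–Witten invariants*, Compos. Math. 156 (2020).

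[AMW] D. Abramovich, S. Marcus and J. Wise, *Comparison theorems for Gromov–Witten invariants of smooth pairs and of degenerations*, Ann. Inst. Fourier 64 (2014).

[AW] D. Abramovich and J. Wise, *Birational invariance in logarithmic Gromov–Witten theory*, Compos. Math. 154 (2018).

[BB] Y. Bae and T.-H. Buelles, *Curves on K3 surfaces in divisibility two*, arXiv:2006.00862.

[Beh] K. Behrend, *Gromov–Witten invariants in algebraic geometry*, Invent. Math. 127 (1997).

[BF] K. Behrend and B. Fantechi, *The intrinsic normal cone*, Invent. Math. 128 (1997).

[Blo] S. Bloch, *Semi-regularity and de Rham cohomology*, Invent. Math. 17 (1972).

[BC] T. Blomme and F. Carocci, *Multiple cover formulas for abelian surfaces via correlated invariants*, arXiv:2512.08357.

[BOPY] J. Bryan, G. Oberdieck, R. Pandharipande and Q. Yin, *Curve counting on abelian surfaces and threefolds*, Algebr. Geom. 5 (2018).

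[CKL] H.-L. Chang, Y.-H. Kiem and J. Li, *Torus localization and wall crossing for cosection localized virtual cycles*, Adv. Math. 308 (2017).

[CL] H.-L. Chang and J. Li, *Gromov–Witten invariants of stable maps with fields*, Int. Math. Res. Not. (2012).

[FM] W. Fulton and R. MacPherson, *Categorical framework for the study of singular spaces*, Mem. Amer. Math. Soc. 243 (1981).

[GS] M. Gross and B. Siebert, *Logarithmic Gromov–Witten invariants*, J. Amer. Math. Soc. 26 (2013).

[Her] L. Herr, *The log product formula*, Algebra Number Theory 17 (2023).

[KKMS] G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, *Toroidal embeddings I*, Lecture Notes in Math. 339, Springer, 1973.

[KL1] Y.-H. Kiem and J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).

[KL2] Y.-H. Kiem and J. Li, *Low degree GW invariants of spin surfaces*, Pure Appl. Math. Q. 7 (2011).

[KL3] Y.-H. Kiem and J. Li, *Quantum singularity theory via cosection localization*, J. Reine Angew. Math. 766 (2020).

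[KKP] B. Kim, A. Kresch and T. Pantev, *Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee*, J. Pure Appl. Algebra 179 (2003).

[KLR] B. Kim, H. Lho and H. Ruddat, *The degeneration formula for stable log maps*, Manuscripta Math. 170 (2023).

[KO] B. Kim and J. Oh, *Localized Chern characters for 2-periodic complexes*, Selecta Math. 28 (2022).

[Kr] A. Kresch, *On the geometry of Deligne–Mumford stacks*, Proc. Sympos. Pure Math. 80 (2009).

[LL] J. Lee and N. C. Leung, *Yau–Zaslow formula on K3 surfaces for non-primitive classes*, Geom. Topol. 9 (2005).

[Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002); arXiv:math/0110113.

[Man] C. Manolache, *Virtual pull-backs*, J. Algebraic Geom. 21 (2012).

[Mas] D. Massey, *The Sebastiani–Thom isomorphism in the derived category*, Compos. Math. 125 (2001).

[MPT] D. Maulik, R. Pandharipande and R. P. Thomas, *Curves on K3 surfaces and modular forms*, J. Topol. 3 (2010).

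[MR] D. Maulik and D. Ranganathan, *Gromov–Witten theory, degenerations, and the tautological ring*, arXiv:2510.04779.

[NS] T. Nishinou and B. Siebert, *Toric degenerations of toric varieties and tropical curves*, Duke Math. J. 135 (2006).

[PS] C. Peters and J. Steenbrink, *Mixed Hodge structures*, Springer, 2008.

[PV] A. Polishchuk and A. Vaintrob, *Algebraic construction of Witten's top Chern class*, Contemp. Math. 276 (2001).

[Ran] D. Ranganathan, *Logarithmic Gromov–Witten theory with expansions*, Algebr. Geom. 9 (2022).

[St] *The Stacks Project*.

[TZ] M. F. Tehrani and A. Zinger, *On the refined symplectic sum formula for Gromov–Witten invariants*, arXiv:1412.8205.

[Vis] A. Vistoli, *Intersection theory on algebraic stacks and on their moduli spaces*, Invent. Math. 97 (1989).
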